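\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Ent{\mathbf H}
\def\Inf{\mathbf I}
\def\bw{\mathbf w}
\def\bW{\mathbf W}
\DeclareMathOperator{\Bohr}{Bohr}

\begin{document}

\title{On sumsets, progressions and collinear points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
B\"or\"oczky, Santos and Serra showed that the $d$-dimensional sets with the smallest sumset are, with one exception, unions of $d$ parallel arithmetic progressions. We assume only that $A\subset\R^d$ satisfies $|A+A|\le K|A|$, and prove that $A$ has density $K^{-O(1)}$ in a large proper progression of rank $O(\log K)$. It follows that some line contains $K^{-O(1)}|A|^{c/\log K}$ points of $A$, and that the least number of midpoints determined by $n$ points with no three collinear is $n\exp(\Theta(\sqrt{\log n}))$. We also cover $A$ by $K^{O(\log\log K)}$ translates of a progression of rank $O(\log K)$ and size at most $|A|$. This form of Freiman's theorem is optimal by an example of Lovett and Regev.
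\end{abstract}

\section{Introduction}

This paper studies the structure of a finite set in real affine space whose sumset is small. General references for the subject are I.Z. Ruzsa \cite{Ruz09}, T. Tao, V. Vu \cite{TaV06} and T. Sanders \cite{San13}.

By a classical lemma of G. Freiman \cite{Fre73}, a finite set $A$ whose affine hull has dimension $d$ satisfies
\begin{equation}
\label{Freiman}
|A+A|\geq (d+1)|A|-\frac{d(d+1)}2.
\end{equation}
M. Matolcsi and I.Z. Ruzsa \cite{MaR10} extended \eqref{Freiman} to sums $A+kB$, and K.J. B\"or\"oczky, F. Santos and O. Serra \cite{BSS14} found all cases of equality. According to their list, an extremal set for \eqref{Freiman} is a union of $d$ arithmetic progressions with a common difference, apart from one configuration of $d+4$ points.

Freiman's inverse problem asks how much of this structure remains under the much weaker hypothesis $|A+A|\le K|A|$. We answer two forms of the question, up to absolute constants in the exponents: how many points of $A$ have to be collinear, and how many translates of a progression of rank $O(\log K)$ are needed to cover $A$.

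A \emph{progression of rank $k$} in an abelian group is a set
\begin{equation}
\label{progression}
P=\{x_0+n_1x_1+\ldots+n_kx_k:\ n_i\in\Z,\ 0\le n_i<M_i\},
\end{equation}
where $M_1,\ldots,M_k$ are positive integers. It is \emph{proper} if $|P|=M_1\cdots M_k$. The group generated by $A-A$ is denoted by $\Lambda(A)$. Sets are non-empty, logarithms are natural, and $c,C$ stand for positive absolute constants whose values may change from line to line.

Freiman's theorem states that if $|A+A|\le K|A|$, then $A$ is covered by boundedly many translates of a progression of bounded rank and of size at most $|A|$. Successively better bounds are due to I.Z. Ruzsa \cite{Ruz94}, M.-C. Chang \cite{Cha02}, T. Schoen \cite{Sch11}, and T. Sanders and S.V. Konyagin (see \cite{San12,San13}). The strongest one known to us is the following. Here a \emph{convex progression} of rank $k$ is the image, under an affine homomorphism, of the set of integer points of a symmetric convex body in $\R^k$.

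\begin{theo}[R. Raghavan \cite{Rag25}]
\label{Raghavan}
Let $\varepsilon>0$ and $K\ge 2$, and let $A\subset\R^d$ be finite with $|A+A|\le K|A|$. For some $L=O_\varepsilon((\log K)^{1+\varepsilon})$, the set $A$ is covered by $e^L$ translates of a convex progression of rank at most $L$ and size at most $e^L|A|$.
\end{theo}

The polynomial Freiman--Ruzsa conjecture predicts that $L=O(\log K)$ suffices. W.T. Gowers, B. Green, F. Manners and T. Tao \cite{GGMT25} proved its analogue in characteristic two. They also obtained its weak form for sets of integer points (Theorem~\ref{weakPFR} below), which bounds the dimension of a large subset of $A$ but provides no progression.

In our main result, the rank of the progression and the density of $A$ in it have the conjectured order whenever $\varepsilon$ is fixed.

\begin{theo}
\label{main}
Let $K\ge 16$ and $1/\log\log K\le\varepsilon\le 1$. If $A\subset\R^d$ is finite and $|A+A|\le K|A|$, then there is a proper progression $P\subset A+\Lambda(A)$ such that
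\begin{description}
\item{(i)} the rank of $P$ is at most $C\log K$;
\item{(ii)} $|A\cap P|\ge K^{-C/\varepsilon}|P|$;
\item{(iii)} $|P|\ge\exp\left(-C\varepsilon^{-1}(\log K)^{1+\varepsilon}\right)|A|$.
\end{description}
\end{theo}

The constant depends neither on $d$ nor on $\varepsilon$, and there is an analogous statement in every finite abelian group (Theorem~\ref{finite}). Each end of the range of $\varepsilon$ leads to an optimal result. The choice $\varepsilon=1/\log\log K$ gives the following form of Freiman's theorem.

\begin{coro}
\label{cover}
Let $K\ge 16$. If $A\subset\R^d$ is finite and $|A+A|\le K|A|$, then $A$ is covered by $K^{C\log\log K}$ translates of a proper progression of rank at most $C\log K$ and size at most $|A|$.
\end{coro}

S. Lovett and O. Regev \cite{LoR17} constructed sets, with $K$ arbitrarily large, for which any progression of rank $O(\log K)$ and size at most $|A|$ contains at most $K^{-c\log\log K}|A|$ points of $A$. Hence the exponent $\log\log K$ in Corollary~\ref{cover} has the right order.

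The choice $\varepsilon=1$ gives the counterpart of the parallel progressions of \cite{BSS14}.

\begin{coro}
\label{line}
Let $K\ge 2$. If $A\subset\R^d$ is finite and $|A+A|\le K|A|$, then there is an arithmetic progression $D$ with
\[
|D|\ge K^{-C}|A|^{c/\log K}\quad\mbox{ and }\quad |A\cap D|\ge K^{-C}|D|.
\]
Moreover, $A$ is covered by $K^{C}|A|^{1-c/\log K}$ parallel lines.
\end{coro}

Corollary~\ref{line} is sharp in the whole range of the parameters. To express this, fix any $d\ge2$, and let $\sigma(n,\ell)$ be the minimum of $|A+A|/|A|$ over the sets $A\subset\R^d$ of $n$ points having at most $\ell$ points on any line.

\begin{theo}
\label{sigma}
For all integers $2\le\ell<n$,
\[
c\,\min\left\{\sqrt{\log n},\frac{\log n}{\log\ell}\right\}
\le\log\sigma(n,\ell)\le
C\min\left\{\sqrt{\log n},\frac{\log n}{\log\ell}\right\}.
\]
\end{theo}

The case $\ell=2$ is an old problem. P. Erd\H os, P. Fishburn and Z. F\"uredi \cite{EFF91} asked for the least number $\mu(n)$ of midpoints determined by $n$ points in the plane with no three collinear. The upper bound $n\exp(C\sqrt{\log n})$ comes from the construction of F.A. Behrend \cite{Beh46}; see P. Erd\H os, Z. F\"uredi, J. Pach, I.Z. Ruzsa \cite{EFPR93}, Y.V. Stanchescu \cite{Sta02} and J. Pach \cite{Pac03}. Lower bounds of the form $n(\log n)^c$ were proved in \cite{Sta02} and by T. Sanders \cite{San09}, and $n\exp((\log n)^{1/2-o(1)})$ can be deduced from Theorem~\ref{Raghavan}. Theorem~\ref{sigma} shows that Behrend's construction has the correct order in the exponent.

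\begin{coro}
\label{midpoints}
For all large $n$,
\[
n\,e^{c\sqrt{\log n}}\le\mu(n)\le n\,e^{C\sqrt{\log n}}.
\]
The same bounds hold for the least number of difference vectors determined by $n$ points with no three collinear.
\end{coro}

We do not prove the polynomial Freiman--Ruzsa conjecture itself, which by \cite{LoR17} requires convex progressions. We also leave open whether Theorem~\ref{main} holds with density $K^{-C}$ and size $K^{-C\log\log K}|A|$ at the same time.

The proof of Theorem~\ref{main} works with the set of large Fourier coefficients of $A$ rather than with $A$. It has three steps.
\begin{itemize}
\item After conditioning on a small amount of information, the iterated sums of a random variable with small doubling grow very slowly (Proposition~\ref{growth}).
\item Consequently, a polynomial proportion of the differences of a set with small sumset is almost annihilated by many characters, and the matrix of the phases may be taken to have rank $O(\log K)$ (Proposition~\ref{rank}).
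\item If the set consists of large Fourier coefficients of $A$, then these characters are points of the original group, and they yield a progression on a translate of which $A$ is dense (Theorem~\ref{finite}).
\end{itemize}

Several ideas are borrowed. Claim~\ref{fibre} is an instance of the fibring inequality of \cite{GMT25,GGMT25}. Minimizing an entropy functional with a penalty term comes from \cite{GGMT25}, and it is close in spirit to the argument of G. Petridis \cite{Pet12}. Entropy and Fourier analysis were combined for Freiman's theorem in \cite{Rag25}. The route from slow growth to Bohr sets and lattice points follows \cite{San13}, and the additive structure of large Fourier coefficients was studied by I.D. Shkredov \cite{Shk08}. Theorem~\ref{Raghavan} is not used.

Section~\ref{sectools} collects the known results that we need. The entropy argument is in Section~\ref{secgrowth}, and it is turned into a statement on Bohr sets in Sections~\ref{secbohr} and~\ref{secrank}. We treat finite groups in Section~\ref{secfinite}, and deduce Theorem~\ref{main} in Section~\ref{secmain}. The remaining statements of this introduction are proved in Section~\ref{seccons}.

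\section{Some facts about sumsets and lattices}
\label{sectools}

We write $kA$ for the sum of $k$ copies of $A$. The following two facts are standard (see \cite[Chapters 2 and 6]{TaV06}). They are the Pl\"unnecke--Ruzsa inequality and the Balog--Szemer\'edi--Gowers theorem.

\begin{lemma}
\label{standard}
Let $A$ be a finite subset of an abelian group, and let $K\ge2$.
\begin{description}
\item{(i)} If $|A+A|\le K|A|$ or $|A-A|\le K|A|$, then $|kA-lA|\le K^{k+l}|A|$ for all $k,l\ge0$.
\item{(ii)} If $a_1+a_2=a_3+a_4$ has at least $|A|^3/K$ solutions in $A$, then some $B\subset A$ satisfies $|B|\ge K^{-C}|A|$ and $|B+B|\le K^C|B|$.
\end{description}
\end{lemma}

The deepest result we quote is the next one. It is proved in \cite{GGMT25} by means of a reduction due to B. Green, F. Manners and T. Tao \cite{GMT25}.

\begin{theo}[Gowers-Green-Manners-Tao]
\label{weakPFR}
Let $K\ge2$. If $Y\subset\Z^s$ is finite and $|Y+Y|\le K|Y|$, then an affine subspace of dimension at most $C\log K$ contains at least $K^{-C}|Y|$ points of $Y$.
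\end{theo}

Our progressions will be produced by the following well-known consequence of the geometry of numbers. For $k=0$ the factor $(6k)^{-k}$ is read as $1$.

\begin{lemma}
\label{lattice}
Let $\Lambda$ be a lattice of full rank in a $k$-dimensional real vector space, and let $\Omega$ be a convex body in that space with $\Omega=-\Omega$. Then $\Omega\cap\Lambda$ contains a proper progression of rank $k$ and size at least $(6k)^{-k}|\Omega\cap\Lambda|$.
\end{lemma}

\begin{proof}
Let $k\ge1$, and let $\lambda_1\le\ldots\le\lambda_k$ be the successive minima of $\Omega$. By a theorem of M. Henk \cite{Hen02},
\[
|\Omega\cap\Lambda|\le 2^{k-1}\prod_{i=1}^k\left(\frac2{\lambda_i}+1\right).
\]
Choose linearly independent $v_i\in(\lambda_i\cdot\Omega)\cap\Lambda$, and put $M_i=\lfloor 1/(k\lambda_i)\rfloor+1$. The points $\sum n_iv_i$ with $0\le n_i<M_i$ are distinct and lie in $\Omega$, and $2/\lambda_i+1\le 3kM_i$.
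\end{proof}

From here to the end of Section~\ref{secfinite}, $G$ is a finite abelian group. As in \cite[Chapter 4]{TaV06}, we identify $G$ with its dual by fixing a non-degenerate symmetric bilinear form $(\xi,x)\mapsto\xi\cdot x\in\R/\Z$. We write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to the nearest integer, so that $|e(\theta)-1|\ge4\|\theta\|$. For functions $f,g$ on $G$, we set
\[
\widehat f(\xi)=\sum_{x}f(x)e(-\xi\cdot x),\qquad f*g(x)=\sum_yf(y)g(x-y),\qquad \tau_bf(x)=f(x-b).
\]
Plancherel's identity then reads $\sum_\xi|\widehat f(\xi)|^2=|G|\sum_x|f(x)|^2$. The uniform probability distribution on $B\subset G$ is denoted by $u_B$. For $S\subset G$ and $\delta>0$, we put
\[
\Bohr(S,\delta)=\{x\in G:\ \|\xi\cdot x\|\le\delta\mbox{ for all }\xi\in S\}.
\]

\section{The growth of iterated sums}
\label{secgrowth}

All random variables take finitely many values. We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information, and refer to T.M. Cover, J.A. Thomas \cite{CoT06} for their basic properties.

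Let $X$ take values in $G$, and let $W$ be any random variable jointly distributed with $X$. For independent copies $(X_1,W_1),(X_2,W_2),\ldots$ of the pair $(X,W)$, we define
\[
h_W(m)=\Ent(X_1+\ldots+X_m\mid W_1,\ldots,W_m),\qquad m\ge1.
\]
Independent $G$-valued variables $Y_1,Y_2,Y_3$ satisfy
\[
0\le\Ent(Y_1+Y_2+Y_3)-\Ent(Y_1+Y_2)\le\Ent(Y_2+Y_3)-\Ent(Y_2),
\]
where the second inequality is due to V.A. Kaimanovich and A.M. Vershik \cite{KaV83}. The $X_i$ remain independent when the values of the $W_i$ are fixed. Therefore
\begin{equation}
\label{concave}
\mbox{$h_W$ is non-decreasing and concave.}
\end{equation}

We will modify $W$ by revealing, in addition, the sum of $X$ and $t$ fresh copies of it.

\begin{claim}
\label{fibre}
For every $W$ and $t\ge1$, there is a random variable $W'$, jointly distributed with $X$, such that
\begin{eqnarray*}
h_{W'}(1)&=&h_W(1)-\bigl(h_W(t+1)-h_W(t)\bigr),\\
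h_{W'}(2)&\le&h_W(2)-\bigl(h_W(2t+2)-h_W(2t)\bigr).
\end{eqnarray*}
\end{claim}

\begin{proof}
If $Y$ and $Z$ are independent given $U$, then the chain rule gives
\begin{equation}
\label{chain}
\Ent(Y\mid Y+Z,U)=\Ent(Y\mid U)+\Ent(Z\mid U)-\Ent(Y+Z\mid U).
\end{equation}
Take $t$ independent copies $(X_i,W_i)$ of $(X,W)$, independent also of $(X,W)$, and set
\[
Z=X_1+\ldots+X_t,\qquad U=(W,W_1,\ldots,W_t),\qquad W'=(X+Z,U).
\]
The first assertion is \eqref{chain} with $Y=X$. For the second, let $(X^*,Z^*,U^*)$ be an independent copy of $(X,Z,U)$. Then
\begin{eqnarray*}
h_{W'}(2)&=&\Ent(X+X^*\mid X+Z,\,X^*+Z^*,\,U,U^*)\\
&\le&\Ent(X+X^*\mid X+X^*+Z+Z^*,\,U,U^*),
\end{eqnarray*}
and the last expression equals $h_W(2)+h_W(2t)-h_W(2t+2)$ by \eqref{chain}.
\end{proof}

Concavity alone allows $h_W$ to grow linearly. The point of the next statement is that a functional involving only $h_W(1)$ and $h_W(2)$ controls all scales at once. In particular, the loss in (i) does not depend on $M$.

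\begin{prop}
\label{growth}
Let $r\ge1$, $0<\eta\le1$ and $M\ge1$, and suppose that $\Ent(X_1+X_2)\le\Ent(X)+r$ for independent copies $X_1,X_2$ of $X$. Then there is a random variable $W$ such that
\begin{description}
\item{(i)} $h_W(1)\ge\Ent(X)-r/\eta$;
\item{(ii)} $h_W(m)-h_W(1)\le 4r\,m^{2\eta}/\eta$ for $1\le m\le M$.
\end{description}
\end{prop}

\begin{proof}
Consider
\[
\Phi(W)=\bigl(h_W(2)-h_W(1)\bigr)+\eta\bigl(\Ent(X)-h_W(1)\bigr),
\]
where $(X,W)$ ranges over all joint distributions with the given first marginal. Both terms are non-negative, and $\Phi(W)\le r$ if $W$ is constant. Hence we can fix $W$ with
\[
\Phi(W)\le r\quad\mbox{ and }\quad\Phi(W)\le\inf\Phi+1/M.
\]
Let $h=h_W$. The first inequality gives (i), and also $h(2)-h(1)\le r$.

For $t\ge1$, the variable $W'$ of Claim~\ref{fibre} satisfies $\Phi(W')\ge\Phi(W)-1/M$. It follows that
\begin{equation}
\label{critical}
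h(2t+2)-h(2t)\le(1+\eta)\bigl(h(t+1)-h(t)\bigr)+1/M.
\end{equation}
Put $\Delta_j=h(2^{j+1})-h(2^j)$. Summing \eqref{critical} over $2^j\le t<2^{j+1}$, we obtain
\[
\Delta_{j+1}\le(1+\eta)\Delta_j+2^j/M.
\]
As $\Delta_0\le r$, induction yields $\Delta_j\le(1+\eta)^j\bigl(r+(2^j-1)/M\bigr)$. Thus $\Delta_j\le2r(1+\eta)^j$ whenever $2^j\le M$.

Finally, let $2\le m\le M$ and $J=\lceil\log_2m\rceil$. Then
\[
h(m)-h(1)\le\sum_{j=0}^{J-1}\Delta_j\le\frac{2r}{\eta}(1+\eta)^J\le\frac{4r}{\eta}\,e^{\eta\log_2m}\le\frac{4r}{\eta}\,m^{2\eta}.
\qedhere
\]
\end{proof}

\section{Sets with small sumset and Bohr sets}
\label{secbohr}

In this section and the next one, $r$ exceeds a sufficiently large absolute constant $r_0$, and
\begin{equation}
\label{setting}
B\subset G,\qquad|B+B|\le e^r|B|,\qquad\frac1{\log r}\le\varepsilon\le1,\qquad L=\frac{96\,r^{1+\varepsilon}}{\varepsilon}.
\end{equation}

\begin{prop}
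\label{bohr}
Under the assumptions \eqref{setting}, there is a set $S\subset G$ such that
\[
|S|\ge e^{-3L}\,\frac{|G|}{|B|}\quad\mbox{ and }\quad
\left|(B-B)\cap\Bohr(S,r^{-2})\right|\ge e^{-50r/\varepsilon}|B|.
\]
\end{prop}

\begin{proof}
Let $X$ be uniform on $B$. We apply Proposition~\ref{growth} with $\eta=\varepsilon/24$ and $M=r^{12}$, and obtain $W$ such that $h=h_W$ satisfies
\begin{eqnarray}
\label{hlow}
h(1)&\ge&\log|B|-24r/\varepsilon,\\
\label{hup}
h(n)-h(1)&\le&L\mbox{ \ for $1\le n\le r^{12}$}.
\end{eqnarray}
Put $m=\lceil r^8\rceil$ and $t=\lceil2L\rceil+1$. Since $r$ is large, we have $L\le r^3$ and $tm+1\le r^{12}$.

Let $\nu_w$ be the distribution of $X$ given $W=w$. By a \emph{block} we mean a sequence $\bw=(w_1,\ldots,w_m)$ of values of $W$. A random block $\bW$ consists of $m$ independent copies of $W$. For a block $\bw$ and a value $w$ of $W$, we define
\begin{eqnarray*}
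\nu_{\bw}&=&\nu_{w_1}*\ldots*\nu_{w_m},\\
S(\bw)&=&\{\xi\in G:\ |\widehat{\nu_{\bw}}(\xi)|\ge1/2\},\\
B(\bw,w)&=&\{b\in B:\ \|\tau_b\nu_{\bw}-\nu_{\bw}*\nu_w\|_1\le r^{-2}\}.
\end{eqnarray*}
We call $\bw$ \emph{good} if the event $X\in B(\bw,W)$ has probability at least $1/2$. We will take $S=S(\bw)$ for a suitable good block.

\medskip
\noindent{\it Most blocks are good.} For distributions $\rho,\nu$ on $G$, the difference $\Ent(\rho*\nu)-\Ent(\rho)$ is the average, over $b$ distributed according to $\nu$, of the Kullback--Leibler divergence of $\tau_b\rho$ from $\rho*\nu$. So Pinsker's inequality gives
\[
\sum_b\nu(b)\,\|\tau_b\rho-\rho*\nu\|_1^2\le2\bigl(\Ent(\rho*\nu)-\Ent(\rho)\bigr).
\]
Let $\bW$ be a random block independent of $(X,W)$. Averaging the last inequality, and using \eqref{concave} and \eqref{hup}, we get
\[
\mathbb E\,\|\tau_X\nu_{\bW}-\nu_{\bW}*\nu_W\|_1^2\le2\bigl(h(m+1)-h(m)\bigr)\le\frac{2L}m\le2r^{-5}.
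\]
By Markov's inequality, $X\notin B(\bW,W)$ has probability at most $2/r\le1/32$. Therefore
\begin{equation}
\label{mostgood}
\mbox{a random block is good with probability at least $15/16$.}
\end{equation}

\medskip
\noindent{\it Every good block satisfies the second inequality.} Let $\bw$ be good, and let $B'$ be a largest one among the sets $B(\bw,w)$. Conditioning on whether $X\in B(\bw,W)$ or not, we obtain
\[
h(1)=\Ent(X\mid W)\le\log2+\tfrac12\log|B'|+\tfrac12\log|B|.
\]
Hence $|B'|\ge e^{-50r/\varepsilon}|B|$ by \eqref{hlow}. If $b,b'\in B'$ and $\xi\in S(\bw)$, then
\[
2\|\xi\cdot(b-b')\|\le|e(\xi\cdot(b-b'))-1|\,|\widehat{\nu_{\bw}}(\xi)|\le\|\tau_b\nu_{\bw}-\tau_{b'}\nu_{\bw}\|_1\le2r^{-2}.
\]
Thus $B'-B'\subset(B-B)\cap\Bohr(S(\bw),r^{-2})$.

\medskip
\noindent{\it Some good block satisfies the first inequality.} Take $tm$ independent copies $(X_i,W_i)$ of $(X,W)$, independent also of $(X,W)$. Let $Z=X_1+\ldots+X_{tm}$, and regard $U=(W_1,\ldots,W_{tm})$ as a sequence of $t$ random blocks. By independence,
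\[
\Inf(X+Z;W\mid U)\le\Inf(X,Z;W\mid U)=\Inf(X;W)=\log|B|-h(1),
\]
and so \eqref{hup} yields
\[
\Ent(X+Z\mid U)=h(tm+1)+\Inf(X+Z;W\mid U)\le\log|B|+L.
\]
Given $U=(\bw_1,\ldots,\bw_t)$, the distribution of $X+Z$ is
\[
\rho=u_B*\nu_{\bw_1}*\ldots*\nu_{\bw_t},
\]
whose entropy is at least $\log|B|$. By Markov's inequality, $\Ent(\rho)\le\log|B|+2L$ with probability at least $1/2$. By \eqref{mostgood} and Markov's inequality, at least $3t/4$ of the blocks are good with probability at least $3/4$. We fix $\bw_1,\ldots,\bw_t$ with both properties.

Jensen's inequality gives $\sum_x\rho(x)^2\ge e^{-\Ent(\rho)}$, and therefore
\begin{equation}
\label{mass}
\sum_{\xi\in G}|\widehat{u_B}(\xi)|^2\prod_{i=1}^t|\widehat{\nu_{\bw_i}}(\xi)|^2\ge e^{-2L}\,\frac{|G|}{|B|}.
\end{equation}
Let $S^*$ be the union of the sets $S(\bw_i)$ over the good blocks $\bw_i$. If $\xi\notin S^*$, then the product in \eqref{mass} is at most $4^{-3t/4}\le e^{-t}\le\frac12e^{-2L}$. Since $\sum_\xi|\widehat{u_B}(\xi)|^2=|G|/|B|$, these $\xi$ contribute at most half of the right-hand side of \eqref{mass}. Every term of the sum is at most $1$, so $|S^*|\ge\frac12e^{-2L}|G|/|B|$. As $2t\le e^L$, one of the good blocks has $|S(\bw_i)|\ge e^{-3L}|G|/|B|$.
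\end{proof}

\section{Reducing the rank}
\label{secrank}

Let $E,S\subset G$ satisfy $\|\xi\cdot x\|\le1/10$ for all $x\in E$ and $\xi\in S$. We call $(E,S)$ a \emph{dual pair}, and write $\theta(x,\xi)$ for the representative of $\xi\cdot x$ in $[-\frac1{10},\frac1{10}]$. The \emph{rank} of the pair is the rank of the real matrix $(\theta(x,\xi))_{x\in E,\,\xi\in S}$. We first bound this rank by looking at the rows, and then use the columns to build a progression.

\begin{prop}
\label{rank}
Under the assumptions \eqref{setting}, there is a dual pair $(E,S)$ of rank at most $Cr$ such that
\[
E\subset B-B,\qquad|E|\ge e^{-Cr/\varepsilon}|B|,\qquad|S|\ge e^{-3L}\,\frac{|G|}{|B|}.
\]
\end{prop}

\begin{proof}
Let $S$ be given by Proposition~\ref{bohr}. We put $I=\lceil1/\varepsilon\rceil$ and
\[
F_i=(B-B)\cap\Bohr(S,4^ir^{-2})\mbox{ \ for $i=0,\ldots,I$}.
\]
Lemma~\ref{standard} (i) gives $|F_I|\le e^{2r}|B|\le e^{52rI}|F_0|$. Hence $|F_{i+1}|\le e^{52r}|F_i|$ for some $i<I$, and we set $F=F_i$. Since $i<1/\varepsilon\le\log r$, we have $4^ir^{-2}\le r^{\log4-2}\le1/10$. Thus $(F,S)$ is a dual pair, and $|F|\ge e^{-50r/\varepsilon}|B|$.

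Next we show that
\begin{equation}
\label{FF}
|F+F|\le e^{57r}|F|.
\end{equation}
The set $F+F+B\subset3B-2B$ has at most $e^{5r}|B|$ elements. So one of its elements has at least $e^{-5r}|F+F|$ representations $y+b$ with $y\in F+F$ and $b\in B$. Fix one of them, $y_0+b_0$. For each of these representations, the difference $y-y_0=b_0-b$ lies in $F_{i+1}$, and it determines the representation. Therefore $e^{-5r}|F+F|\le|F_{i+1}|$, which proves \eqref{FF}.

For $x\in F$, let $\varphi(x)=(\theta(x,\xi))_{\xi\in S}\in\frac1{|G|}\Z^S$, and let $Y=\varphi(F)$. If $x_1+x_2=x_3+x_4$ in $F$, then the coordinates of $\varphi(x_1)+\varphi(x_2)-\varphi(x_3)-\varphi(x_4)$ are integers of absolute value at most $2/5$, so they vanish. It follows that the graph $\widetilde F=\{(x,\varphi(x)):x\in F\}$ satisfies $|\widetilde F+\widetilde F|=|F+F|$.

Let $q$ be the size of a largest fibre of $\varphi$. The set $3\widetilde F$ contains a translate of the corresponding fibre of $\widetilde F$ for each element of $Y+Y$, and these translates are disjoint. By \eqref{FF} and Lemma~\ref{standard} (i),
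\[
q\,|Y+Y|\le|3\widetilde F|\le e^{171r}|F|\le e^{171r}q\,|Y|.
\]
Now Theorem~\ref{weakPFR} provides a linear subspace $V_0\subset\R^S$ of dimension at most $Cr$, and a set $Y'\subset Y$ contained in a coset of $V_0$, with $|Y'|\ge e^{-Cr}|Y|$. Translates of $Y'$ by elements of different cosets of $V_0$ are disjoint, so $Y$ meets at most $|Y+Y|/|Y'|\le e^{Cr}$ cosets. Hence some $E\subset F$ with $|E|\ge e^{-Cr}|F|$ is mapped by $\varphi$ into a single coset. The pair $(E,S)$ has rank at most $\dim V_0+1$.
\end{proof}

A \emph{proper coset progression} of rank $k$ in $G$ is a set $H+P$ of size $|H|M_1\cdots M_k$, where $H$ is a subgroup and $P$ is as in \eqref{progression}.

\begin{lemma}
\label{inside}
If $(E,S)$ is a dual pair of rank $k$, then $\Bohr(E,1/10)$ contains a proper coset progression of rank $k$ and size at least $(6k)^{-k}|S|$.
\end{lemma}

\begin{proof}
Let $H$ be the kernel of the homomorphism $\pi:G\to(\R/\Z)^E$ given by $\pi(\xi)=(\xi\cdot x)_{x\in E}$. Let $V\subset\R^E$ be the $k$-dimensional space spanned by the columns $(\theta(x,\xi))_{x\in E}$, $\xi\in S$. We set
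\[
\Lambda=\{v\in V:\ v\bmod1\in\pi(G)\},\qquad\Omega=V\cap[-\tfrac1{10},\tfrac1{10}]^E.
\]
The group $\Lambda$ lies in $\frac1{|G|}\Z^E$ and contains the columns, so it is a lattice of full rank in $V$. The columns lie in $\Omega$, and each of them comes from at most $|H|$ elements of $S$. Thus $|\Omega\cap\Lambda|\ge|S|/|H|$.

Lemma~\ref{lattice} gives a proper progression $Q\subset\Omega\cap\Lambda$ of rank $k$ with $|Q|\ge(6k)^{-k}|S|/|H|$. Reduction modulo $1$ is injective on $\Omega$. Therefore $\pi^{-1}(Q\bmod1)$ is a proper coset progression of rank $k$ and size $|H||Q|$, and it is contained in $\Bohr(E,1/10)$.
\end{proof}

\section{The case of a finite group}
\label{secfinite}

We start by passing from $A$ to its large Fourier coefficients.

\begin{lemma}
\label{spectrum}
Let $K\ge2$, let $A\subset G$ satisfy $|A+A|\le K|A|$, and put $N=|G|/|A|$. Then there is a set $B\subset G$ such that
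\[
K^{-C}N\le|B|\le K^CN,\qquad|B+B|\le K^C|B|,\qquad|\widehat{u_A}(\xi)|^2\ge K^{-C}\mbox{ for $\xi\in B$}.
\]
\end{lemma}

\begin{proof}
The function $g=|\widehat{u_A}|^2$ is the Fourier transform of $\rho=u_A*u_{-A}$. It is even, $0\le g\le1$, and $\sum_\xi g(\xi)=N$. The distribution $\rho$ is supported on $A-A$, which has at most $K^2|A|$ elements. Hence Plancherel's identity and H\"older's inequality give
\begin{equation}
\label{energy}
\sum_{\xi_1+\xi_2=\xi_3+\xi_4}g(\xi_1)g(\xi_2)g(\xi_3)g(\xi_4)=|G|^3\sum_x\rho(x)^4\ge\frac{N^3}{K^6}.
\end{equation}
Let $\Gamma=\{\xi:g(\xi)\ge1/(8K^6)\}$, so that $|\Gamma|\le8K^6N$. For each $j=1,\ldots,4$, the terms of \eqref{energy} with $\xi_j\notin\Gamma$ add up to at most $N^3/(8K^6)$. Therefore the number of solutions of $\xi_1+\xi_2=\xi_3+\xi_4$ in $\Gamma$ is at least
\[
\frac{N^3}{2K^6}\ge\frac{|\Gamma|^3}{2^{10}K^{24}}.
\]
This number is at most $|\Gamma|^3$, so also $|\Gamma|\ge N/(2K^2)$. We conclude by applying Lemma~\ref{standard} (ii) to $\Gamma$.
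\end{proof}

\begin{theo}
\label{finite}
Let $K\ge16$ and $1/\log\log K\le\varepsilon\le1$. If $A$ is a subset of a finite abelian group $G$ and $|A+A|\le K|A|$, then there is a proper coset progression $P\subset G$ with the properties (i), (ii) and (iii) of Theorem~\ref{main}.
\end{theo}

\begin{proof}
Let $N$ and $B$ be as in Lemma~\ref{spectrum}. We put $r=C_0\log K$, where the absolute constant $C_0\ge1$ is so large that $r>r_0$ and $|B+B|\le e^r|B|$. Then \eqref{setting} holds. Proposition~\ref{rank} gives a dual pair $(E,S)$ of rank $k\le Cr$ with
\[
E\subset B-B,\qquad|E|\ge K^{-C/\varepsilon}N,\qquad|S|\ge e^{-CL}|A|.
\]
Let $P_0\subset\Bohr(E,1/10)$ be the proper coset progression of Lemma~\ref{inside}. Since $r\log r\le r^{1+\varepsilon}/\varepsilon\le L$, we have $|P_0|\ge e^{-CL}|A|$. Thus every translate of $-P_0$ satisfies (i) and (iii), and it remains to find one that satisfies (ii).

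We have $\sum_z|B\cap(z+E)|=|B||E|$. The non-zero terms have $z\in2B-B$, and $|2B-B|\le e^{3r}|B|$. So we can fix $z\in G$ with
\[
|B\cap(z+E)|\ge e^{-3r}|E|\ge K^{-C/\varepsilon}N.
\]
Let $f$ be the convolution of $u_A$ with the function $x\mapsto e(z\cdot x)u_{P_0}(x)$. Then
\[
|f|\le u_A*u_{P_0}\quad\mbox{ and }\quad\widehat f(\xi)=\widehat{u_A}(\xi)\,\widehat{u_{P_0}}(\xi-z).
\]
As $P_0\subset\Bohr(E,1/10)$, the real part of $\widehat{u_{P_0}}$ is at least $\cos(\pi/5)>1/2$ on $E$. Therefore $|\widehat f|^2\ge K^{-C}$ on $B\cap(z+E)$. Since $u_A*u_{P_0}$ is a probability distribution, we deduce that
\[
\max_y\,u_A*u_{P_0}(y)\ge\sum_y|f(y)|^2=\frac1{|G|}\sum_\xi|\widehat f(\xi)|^2\ge\frac{K^{-C/\varepsilon}N}{|G|}=\frac{K^{-C/\varepsilon}}{|A|}.
\]
Finally, $u_A*u_{P_0}(y)=|A\cap(y-P_0)|/(|A||P_0|)$. Hence $P=y-P_0$ satisfies (ii) if $y$ attains the maximum.
\end{proof}

\section{Proof of Theorem~\ref{main}}
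\label{secmain}

We may assume that $0\in A$ and $|A|\ge2$, and we identify $\Lambda(A)$ with $\Z^s$. First we find the progression in $\Q^s$, and then we move it into $\Z^s$.

For a large prime $p$, reduction modulo $p$ is injective on $A$, and it does not increase $|A+A|$. Apply Theorem~\ref{finite} to the image of $A$ in $(\Z/p\Z)^s$. By (ii), the resulting coset progression has at most $K^{C/\varepsilon}|A|<p$ elements. So its subgroup is trivial, and it has the form \eqref{progression}.

We record its rank $k$, the lengths $M_1,\ldots,M_k$, the set $A'$ of the points of $A$ whose images lie in it, and the coordinates $n(a)=(n_1(a),\ldots,n_k(a))$ of each $a\in A'$. These data range over a finite set that does not depend on $p$. We fix data that occur for infinitely many primes. Modulo each of these primes, there are $x_0,\ldots,x_k$ with
\begin{eqnarray}
\label{equations}
x_0+\sum_{i=1}^kn_i(a)x_i&=&a\mbox{ \ for all $a\in A'$},\\
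\label{properness}
\sum_{i=1}^km_ix_i&\ne&0\mbox{ \ for all $m\in\Z^k\setminus\{0\}$ with $|m_i|<M_i$}.
\end{eqnarray}
A linear system with integer coefficients that is inconsistent over $\Q$ is inconsistent modulo every large prime. Hence the solutions of \eqref{equations} with $x_i\in\Q^s$ form a non-empty affine space. If one of the sums in \eqref{properness} vanished on this whole space, then its vanishing would be a rational linear consequence of \eqref{equations}, and it would follow from \eqref{equations} modulo every large prime as well. So each condition in \eqref{properness} excludes only a proper affine subspace, and finitely many of these do not cover an affine space over $\Q$. We obtain a proper progression $P_1\subset\Q^s$ with lengths $M_1,\ldots,M_k$ that contains $A'$. It satisfies (i) and (iii), and $|A'|\ge K^{-C/\varepsilon}|P_1|$.

If $k=0$, then $P_1=A'\subset\Z^s$ and we are done. Otherwise let $\psi(n)=\sum_{i=1}^kn_ix_i$, and consider
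\[
\Lambda=\{n\in\Z^k:\ \psi(n)\in\Z^s\},\qquad\Omega=\prod_{i=1}^k[-M_i/3,M_i/3].
\]
The lattice $\Lambda$ has finite index in $\Z^k$. Cut each interval $[0,M_i)$ into three equal parts. One of the resulting $3^k$ boxes contains $n(a)$ for at least $3^{-k}|A'|$ points $a\in A'$, and the differences of these vectors lie in $\Omega\cap\Lambda$. The map $\psi$ is injective on $\Omega\cap\Lambda$ by \eqref{properness}. Thus Lemma~\ref{lattice} gives a proper progression $P_2\subset\psi(\Omega\cap\Lambda)\subset\Z^s$ of rank $k$ with
\[
|P_2|\ge(18k)^{-k}|A'|.
\]
Since $k\log(18k)\le C\varepsilon^{-1}(\log K)^{1+\varepsilon}$, it satisfies (i) and (iii). Moreover $|A'-P_2|\le|P_1-\psi(\Omega\cap\Z^k)|\le2^k|P_1|$. So some $y\in A'-P_2\subset\Z^s$ has
\[
|A'\cap(y+P_2)|\ge\frac{|A'||P_2|}{2^k|P_1|}\ge K^{-C/\varepsilon}|P_2|,
\]
and $P=y+P_2$ has all the required properties. \qed

\section{Coverings, lines and midpoints}
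\label{seccons}

\begin{proof}[\bf Proof of Corollary~\ref{cover}]
For $\varepsilon=1/\log\log K$ we have $(\log K)^{\varepsilon}=e$. Hence Theorem~\ref{main} gives a proper progression $P$ of rank $k\le C\log K$ such that $A'=A\cap P$ satisfies
\[
|A'|\ge K^{-C\log\log K}|A|\quad\mbox{ and }\quad|P|\le K^{C\log\log K}|A|.
\]
Following Ruzsa's covering argument, choose a maximal $T\subset A$ for which the sets $a+A'$, $a\in T$, are disjoint. Then $|T|\le K|A|/|A'|$ and $A\subset T+P-P$. In turn, $P-P$ is covered by $2^k$ translates of $P$.

As long as $|P|>|A|$, we replace some length $M_i\ge2$ by $\lceil M_i/2\rceil$. Each such step multiplies $|P|$ by at most $2/3$, and at most doubles the number of translates needed. There are at most $C\log K\log\log K$ steps.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{line}]
We apply Theorem~\ref{main} with $\varepsilon=1$, and with $K^4$ in place of $K$. For an absolute constant $C_1$, the progression $P$ has rank at most $C_1\log K$ and size at least $\exp(-C_1(\log K)^2)|A|$. We may take the rank to be positive, since lengths equal to $1$ are allowed. The largest length satisfies
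\[
M_i\ge|P|^{1/(C_1\log K)}\ge K^{-1}|A|^{1/(C_1\log K)}.
\]
As $P$ is proper, it is a disjoint union of arithmetic progressions of length $M_i$. By (ii), one of them, say $D$, satisfies $|A\cap D|\ge K^{-C}|D|$.

Let $l$ be a line containing $D$. Translates of $A\cap D$ by points on different lines parallel to $l$ are disjoint. So at most $|A+A|/|A\cap D|$ of these lines meet $A$, which is the last assertion.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{sigma}]
Let $A$ have $n$ points, at most $\ell$ of them on any line, and let $K=|A+A|/n$. Since $\ell<n$, the set $A$ is not collinear, and \eqref{Freiman} gives $K\ge2$. Corollary~\ref{line} yields $\ell\ge K^{-C}n^{c/\log K}$, that is,
\[
c\log n\le\log K\log\ell+C(\log K)^2.
\]
One of the two terms on the right is at least $\frac c2\log n$, and this is the lower bound.

For the upper bound we use two known constructions. We may work in any dimension, because a generic linear map to the plane keeps distinct points distinct, creates no collinear triple, and does not increase the size of the sumset.

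First, let $\ell^{k-1}<n\le\ell^k$, and let $A$ consist of any $n$ points of the box
\[
\{1,\ldots,\ell\}^{k-1}\times\{1,\ldots,\lceil n/\ell^{k-1}\rceil\}.
\]
The box has at most $2n$ points, and at most $\ell$ of them on a line. Hence $\sigma(n,\ell)\le2^{k+1}$, where $k\le1+\log n/\log\ell$.

Second, let $k=\lceil\sqrt{\log n}\rceil$ and $M=\lceil n^{1/k}\rceil$, and let $A$ consist of any $n$ points of
\[
\left\{(x,x_1^2+\ldots+x_k^2):\ x\in\{0,\ldots,M-1\}^k\right\}.
\]
These points lie on a paraboloid, so no three are collinear. Using $M\le2n^{1/k}$, we get
\[
|A+A|\le(2M)^k\cdot2kM^2\le8k\,4^kn^{2/k}\,n\le n\,e^{C\sqrt{\log n}}.
\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{midpoints}]
The number of midpoints of pairs of distinct points of $A$ lies between $|A+A|-|A|$ and $|A+A|$. By Lemma~\ref{standard} (i), each of the ratios $|A+A|/|A|$ and $|A-A|/|A|$ is at most the larger of $4$ and the square of the other ratio. Both assertions now follow from Theorem~\ref{sigma} with $\ell=2$.
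\end{proof}

\end{document}
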